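\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\res}{{\restriction}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Quasi-isometry and coarse embeddability of groups]{Finitely generated groups are not classifiable up to quasi-isometry or coarse bi-embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Thomas's conjecture that quasi-isometry between finitely generated groups is a complete $K_\sigma$ equivalence relation. We also show that quasi-isometric embeddability between finitely generated groups is a complete $K_\sigma$ quasi-order, and that coarse embeddability between them is a complete \emph{analytic} quasi-order, hence not Borel. Each of the three relations is strongly invariantly universal for its class.
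\end{abstract}

\maketitle

\section{Introduction}

A central aim of geometric group theory is to classify finitely generated groups by their large scale geometry. These groups form a Polish space $\G$, so the difficulty of the task can be measured by Borel reducibility. For the algebraic relations on $\G$ the answer is known. Isomorphism is complete among countable Borel equivalence relations \cite{TV}, and embeddability is complete among countable Borel quasi-orders \cite{Wil}.

Much less is known about the geometric relations. There are continuum many quasi-isometry classes \cite{Gri,Bow}, and continuum many classes under coarse bi-embeddability \cite{Hum}. Thomas \cite{Tho} showed that quasi-isometry on $\G$ is a non-smooth $K_\sigma$ relation, and that quasi-isometry between connected $4$-regular \emph{graphs} is a complete $K_\sigma$ equivalence relation. He conjectured that the same holds for groups. We know of no earlier proof even that quasi-isometry of groups is harder than isomorphism, or that coarse embeddability of groups is not Borel. We determine the exact complexity of these relations.

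\begin{maintheorem}
On the space of finitely generated groups:
\begin{enumerate}
\item quasi-isometry is a complete $K_\sigma$ equivalence relation;
\item quasi-isometric embeddability is a complete $K_\sigma$ quasi-order;
\item coarse embeddability is a complete analytic quasi-order.
\end{enumerate}
Moreover, each of them is strongly invariantly universal: every relation in the corresponding class is classwise Borel isomorphic to its restriction to some Borel subset of $\G$ closed under isomorphism.
\end{maintheorem}

By (3), classifying finitely generated groups up to coarse bi-embeddability is exactly as hard as classifying separable Banach spaces up to isomorphism \cite{FLR}.

The plan of the proof comes from the work of Calderoni, Mildenberger and Motto Ros on uncountable structures \cite{CMM}, which builds on that of Louveau and Rosendal \cite{LR}. They put a quasi-order in a normal form in which each witness records the pair that it relates, and witnesses can be composed. They code this normal form using labels which no embedding can confuse. Finally they pass from graphs to groups by means of Williams's relators \cite{Wil}. Three things change in our setting.
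\begin{itemize}
\item There are only countably many homomorphisms between two finitely generated groups, so the embeddings we construct cannot be algebraic. We use groups whose Cayley graphs depend only on a pair of graphs with a common vertex set.
\item A coarse embedding need not respect any algebraic structure, so the coded graph has to be recovered from the metric alone.
\item A witness is an arbitrary sequence of integers, whereas based maps with a given Lipschitz constant form a compact set. We store the witness in the rate at which the embedding is proper. Its $r$-th entry bounds the lengths of certain folds of width $r$.
\end{itemize}

Several tools have precedents in geometric group theory. Our groups are variants of graph-wreath products \cite{KM}. Non-algebraic maps between wreath products were used by Dyubina \cite{Dyu}. The study of embeddings through leaves and cycles of leaves follows Genevois and Tessera \cite{GT}. Lemma~\ref{lem:flats} is a top-dimensional homology argument of the kind found in \cite{KK,MSW}. The shears of Section~\ref{sec:qi} are related to the quasi-isometries between central extensions in \cite{Ger,FS}.

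Section~\ref{sec:normal} contains the normal forms, Section~\ref{sec:groups} the passage from graphs to groups, and Section~\ref{sec:labels} the labels. The reductions for (3) and (2) are given in Section~\ref{sec:complete}. The reduction for (1) is given in Section~\ref{sec:qi}, which does not depend on Sections~\ref{sec:labels} and~\ref{sec:complete}. We finish the proof in Section~\ref{sec:univ}, and list consequences and questions in Section~\ref{sec:further}.

\section{Preliminaries and basic notions}

\subsection{Coarse geometry}
Finitely generated groups carry left-invariant word metrics, and $|g|=d(1,g)$. A map $f$ between metric spaces is a \emph{coarse embedding} if there is a nondecreasing $\rho\colon[0,\infty)\to[0,\infty)$, called a \emph{control}, such that for all $p,q$
\[
d(f(p),f(q))\le\rho(d(p,q))\quad\text{and}\quad d(p,q)\le\rho(d(f(p),f(q))).
\]
It is a \emph{quasi-isometric embedding} if $\rho$ can be taken affine. It is a \emph{quasi-isometry} if in addition its image is $C$-dense for some $C$.

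A coarse embedding defined on the vertices of a connected graph is Lipschitz. If the target is also a connected graph and the image is $C$-dense, then the map is a quasi-isometry, with constants depending only on $\rho$ and $C$.

\subsection{Borel reducibility}
A quasi-order $R$ is \emph{Borel reducible} to $R'$ if there is a Borel map $f$ with $x\mathrel Ry\iff f(x)\mathrel{R'}f(y)$. A member of a class of quasi-orders is \emph{complete} if every member of the class is Borel reducible to it. Two quasi-orders are \emph{classwise Borel isomorphic} if there is an isomorphism between their quotient orders which has Borel liftings in both directions. A relation on a Polish space is $K_\sigma$ if it is a countable union of compact sets.

Let $\G_m$ be the compact space of normal subgroups of the free group of rank $m$, each identified with the corresponding marked quotient. Let $\G$ be the disjoint union of the $\G_m$. Isomorphism is a countable Borel equivalence relation on $\G$ \cite{TV}.

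Coarse embeddability is analytic, as one sees by quantifying over the map and its control. For fixed numbers of generators and fixed constants, a diagonal argument shows that the pairs admitting a quasi-isometric embedding, or a quasi-isometry, form a closed set. So these two relations are $K_\sigma$ (see \cite{Tho}).

\subsection{Coxeter groups}
For a countable graph $\Gamma$ let
\[
W(\Gamma)=\langle \tau_p\ (p\in\Gamma)\mid \tau_p^2=1,\ (\tau_p\tau_q)^4=1\text{ for adjacent }p,q\rangle .
\]
A word in the generators is \emph{reduced} if no shorter word represents the same element. A \emph{braid move} replaces a subword $\tau_p\tau_q\tau_p\tau_q$, with $p,q$ adjacent, by $\tau_q\tau_p\tau_q\tau_p$. We use the following standard results \cite[Chapters 3, 7 and 8]{Dav}. They pass from finite to countable graphs by taking increasing unions.

\begin{fact}\label{fact:cox}
\begin{enumerate}
\item For $p\ne q$, the order of $\tau_p\tau_q$ is $4$ if $p,q$ are adjacent, and infinite otherwise.
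\item Every word has a subsequence which is a reduced word for the same element.
\item (Tits) A word is reduced if and only if no sequence of braid moves produces two equal consecutive letters. Any two reduced words for the same element are connected by braid moves.
\item (Davis) Take the Cayley graph of $W(\Gamma)$, with a single edge between $w$ and $w\tau_p$, and fill in each octagon $w\langle\tau_p,\tau_q\rangle$ with $p,q$ adjacent. The resulting complex is contractible.
\end{enumerate}
\end{fact}

The complex in (4) is the whole Davis complex, because any three distinct generators generate an infinite group. By (3), the set $\supp(w)$ of those $p$ for which $\tau_p$ occurs in a reduced word for $w$ is well defined.

\subsection{The base group}
Throughout the paper,
\[
D=\Z^2,\qquad B=D*\langle a\rangle*\langle b\rangle,\qquad A=B\times\Z,
\]
where $a,b$ have infinite order, and we use the standard generators. We write $D$ additively only when working with coordinates. Each element of $B$ has a unique \emph{normal form}, as a product of nontrivial \emph{syllables} from the three factors with consecutive syllables from different factors.

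A \emph{plane} is a left coset of $D$ in $B$. For a plane $\Phi$ and $q\in B$, let $\pi_\Phi(q)$ be the point of $\Phi$ nearest to $q$. Every path from $q$ to $\Phi$ passes through it. The map $\pi_\Phi$ is $1$-Lipschitz. It is constant on every connected subgraph disjoint from $\Phi$, and in particular on every other plane. Put
\[
d_\Phi(p,q)=d(\pi_\Phi(p),\pi_\Phi(q)).
\]
The $D$-syllables of $p^{-1}q$ correspond bijectively to the planes $\Phi$ with $d_\Phi(p,q)>0$, and $d_\Phi(p,q)$ is the length of the syllable. The distance between two such planes is the length of the part of the normal form between the two syllables.

\section{Normal forms}\label{sec:normal}

Let $R$ be an analytic quasi-order on $2^\omega$. Fix a closed set $T\subseteq2^\omega\times2^\omega\times\omega^\omega$ which projects onto $R$. We index $\alpha\in\omega^\omega$ by the integers $r\ge1$. Following \cite[Section 3]{CMM}, we let a \emph{witness} carry the pair it relates, so a witness is a triple $(x,y,\alpha)\in T$.

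Let $u,v\in2^n$. A \emph{chain of length $k$ from $u$ to $v$} is a sequence of witnesses $(x_l,y_l,\alpha_l)_{1\le l\le k}$ such that
\[
x_1\res n=u,\qquad y_l\res n=x_{l+1}\res n\quad(l<k),\qquad y_k\res n=v.
\]
The empty sequence is a chain from $u$ to $u$. Appending a witness $(x,y,\alpha)$ to a chain from $u$ to $x\res n$ gives a chain from $u$ to $y\res n$.

\begin{lemma}\label{lem:chains}
Let $x,y\in2^\omega$, $k_0\in\omega$ and $\beta\in\omega^\omega$. Suppose that for each large $n$ we are given a chain of length at most $k_0$ from $x\res n$ to $y\res n$. Suppose also that for each $r$ and all sufficiently large $n$, the witnesses in the $n$-th chain satisfy $\alpha_l(r)\le\beta(r)$. Then $x\mathrel Ry$.
\end{lemma}

\begin{proof}
Along a subsequence, the chains have the same length $k$ and converge coordinatewise. If $k=0$ then $x=y$. Otherwise, since $T$ is closed, the limit consists of witnesses with $x_1=x$, $y_l=x_{l+1}$ and $y_k=y$. Now use transitivity.
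\end{proof}

For $K_\sigma$ relations only the lengths of chains matter. Let $\Omega=\prod_{n\ge1}\{0,\dots,n\}$, and for $x,y\in\Omega$ put
\[
x\trianglelefteq y\iff\sup\nolimits_n(y_n-x_n)<\infty .
\]
The next lemma is essentially in \cite{LR,Ros}. We include the proof because we need an injective reduction.

\begin{lemma}\label{lem:ksigma}
Every $K_\sigma$ quasi-order $R$ on a Polish space has an injective Borel reduction $\xi$ to $\trianglelefteq$. If $R$ is an equivalence relation, then $x\mathrel Ry$ if and only if $\xi(x)-\xi(y)$ is bounded.
\end{lemma}

\begin{proof}
Write $R$ as an increasing union of compact sets $K_k$, $k\ge1$. For $n\ge1$ take a countable Borel partition of the space into cells of diameter at most $2^{-n}$, and let $[x]_n$ be the cell of $x$. For cells $u,v$ of this partition, let $\delta_n(u,v)\in\omega\cup\{\infty\}$ be the infimum of $k_1+\dots+k_s$ over all sequences of cells $u=u_0,\dots,u_s=v$ such that $u_{l-1}\times u_l$ meets $K_{k_l}$. Then $\delta_n$ satisfies the triangle inequality.

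If $(x,y)\in K_k$, then $\delta_n([x]_n,[y]_n)\le k$ for all $n$. Conversely, suppose that this inequality holds for all large $n$. Each instance is certified by at most $k$ pairs from $K_k$, and passing to a limit as in Lemma~\ref{lem:chains} gives $x\mathrel Ry$.

Assign distinct integers $e(n,u)\ge n$ to the pairs $(n,u)$, where $u$ is a cell of the $n$-th partition. Put $\xi(x)_{e(n,u)}=\min\{n,\delta_n(u,[x]_n)\}$, and let all other coordinates be $0$. The map $\xi$ is Borel. It is injective because $\xi(x)_{e(n,u)}=0$ exactly when $x\in u$. If $(x,y)\in K_k$ then $\xi(y)\le\xi(x)+k$. If $\xi(y)\le\xi(x)+k$, then taking $u=[x]_n$ gives $\delta_n([x]_n,[y]_n)\le k$ for $n>k$, so $x\mathrel Ry$. The last assertion follows by symmetry.
\end{proof}

\section{Coding graphs into groups}\label{sec:groups}

For $S\subseteq A\setminus\{1\}$, let $\Gamma_S$ be the graph on $A$ with edges $\{p,ps\}$ for $p\in A$ and $s\in S$. Put $W_S=W(\Gamma_S)$ and
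\begin{equation}\label{eq:pres}
G_S=W_S\rtimes A=\langle A,\tau\mid\tau^2=1,\ (\tau s\tau s^{-1})^4=1\text{ for }s\in S\rangle .
\end{equation}
We mark $G_S$ by $\tau$ and the five generators of $A$. In the Cayley graph, $(w,p)$ is joined to $(w\tau_p,p)$, and to $(w,q)$ whenever $d(p,q)=1$. By Fact~\ref{fact:cox}(2) and the triangle inequality,
\begin{equation}\label{eq:metric}
d\big((w,p),(w',p')\big)=\min\big\{k+d(p,p_1)+d(p_1,p_2)+\dots+d(p_k,p')\big\},
\end{equation}
where the minimum is over all reduced words $\tau_{p_1}\cdots\tau_{p_k}$ for $w^{-1}w'$. In particular,
\begin{equation}\label{eq:supp}
d\big((w,p),(w',p')\big)\le C\ \Longrightarrow\ \supp(w^{-1}w')\text{ lies within $C$ of both $p$ and $p'$.}
\end{equation}
The sets $\{w\}\times A$ are called \emph{leaves}. The left cosets of $D\times\Z$, in $A$ or in $G_S$, are called \emph{flats}. Leaves are isometric to $A$, flats are isometric to $\Z^3$, and each leaf is partitioned into flats.

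\subsection{Constructing embeddings}
In the second part of the next proposition, non-edges need not be sent to non-edges.

\begin{proposition}\label{prop:flex}
\begin{enumerate}
\item If some bi-Lipschitz bijection of $A$ is an isomorphism from $\Gamma_S$ to $\Gamma_{S'}$, then $G_S$ and $G_{S'}$ are bi-Lipschitz equivalent.
\item Let $\V,\V'\subseteq B\setminus\{1\}$. Let $f\colon B\to B$ be an injective coarse embedding such that $f(p)^{-1}f(pV)\in\V'$ for all $p\in B$ and $V\in\V$. Then $G_{\V\times\Z}$ coarsely embeds into $G_{\V'\times\Z}$. If $f$ is a quasi-isometric embedding, then so is the resulting map.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Such a bijection $f$ induces an isomorphism $f_*\colon W_S\to W_{S'}$. The map $(w,p)\mapsto(f_*(w),f(p))$ and its inverse are Lipschitz.

(2) Let $S=\V\times\Z$ and $S'=\V'\times\Z$. Define an injection $g\colon A\times\{0,1\}\to A$ by
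\[
g((q,m),\varepsilon)=(f(q),2m+\varepsilon).
\]
If $p,q$ are adjacent in $\Gamma_S$, then $g(p,\varepsilon)$ and $g(q,\varepsilon')$ are adjacent in $\Gamma_{S'}$ for all $\varepsilon,\varepsilon'$.

For $p\in A$, let $\varepsilon_p\colon W_S\to\Z/2\Z=\{0,1\}$ be the homomorphism with $\varepsilon_p(\tau_q)=0$ exactly when $q$ is equal or adjacent to $p$. In the Cayley graph of $W_S$, write the letter $\tau_{g(p,\varepsilon_p(w))}$ on the edge $\{w,w\tau_p\}$. This does not depend on which end is called $w$. Around each octagon, the letters alternate between two generators attached to adjacent vertices of $\Gamma_{S'}$. So reading the letters along paths from $1$ gives a well-defined map $\Theta\colon W_S\to W_{S'}$.

Let $U$ be the word read along a geodesic from $w$ to $w'$. Since $g$ is injective, $U$ has no two equal consecutive letters. Suppose that $U$ contains $\tau_P\tau_Q\tau_P\tau_Q$. The corresponding part of the geodesic is then $\tau_p\tau_q\tau_p\tau_q$ with $p\ne q$. Its two $\tau_p$-edges carry the same letter, so $\varepsilon_p(\tau_q)=0$ and $p,q$ are adjacent. Hence the braid move on $U$ is obtained by pushing the geodesic across an octagon. By Fact~\ref{fact:cox}(3), the reduced words for $\Theta(w)^{-1}\Theta(w')$ are exactly the words read along geodesics from $w$ to $w'$.

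Put $F(w,p)=(\Theta(w),g(p,0))$. This map is Lipschitz. Choose a nondecreasing $\rho$ such that $d(p,q)\le\rho(d(g(p,\varepsilon),g(q,\varepsilon')))$ always holds. Suppose that $F(w,p)$ and $F(w',p')$ are at distance $C$. Take a reduced word attaining the minimum in \eqref{eq:metric} for this pair, and pull it back to a reduced word for $w^{-1}w'$. This gives
\[
d\big((w,p),(w',p')\big)\le k+\sum_{l=0}^k\rho(c_l),\qquad\text{where }k+\sum_{l=0}^kc_l=C.
\]
The bound is at most $C+(C+1)\rho(C)$. If $\rho$ is affine, it is at most an affine function of $C$.
\end{proof}

\subsection{Recovering the graph}

\begin{lemma}\label{lem:octagon}
Let $\sigma_1,\dots,\sigma_8$ be nontrivial elements of $W(\Gamma)$ with $\sigma_1\cdots\sigma_8=1$. Suppose that cyclically consecutive ones have disjoint supports. Then some edge of $\Gamma$ joins $\supp(\sigma_1)$ to $\supp(\sigma_8)$.
\end{lemma}

\begin{proof}
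Consider the words of the following two kinds:
\begin{itemize}
\item[(a)] $U_1U_2U_3U_4$, where $U_l$ is a reduced word for $\sigma_l$;
\item[(b)] $U\tau_q\tau_p\tau_q\tau_pU'$, where $p,q$ are adjacent and $U\tau_p$, $\tau_q$, $\tau_p$, $\tau_qU'$ are reduced words for $\sigma_1,\sigma_2,\sigma_3,\sigma_4$.
\end{itemize}
We claim that this set is closed under braid moves. In (a), consecutive factors have no common letter. So an alternating subword of length four either lies in one factor or takes one letter from each of the four. The move then gives a word of kind (a) or (b), respectively.

In (b), the word $U$ does not contain $\tau_q$ and does not end in $\tau_p$. Likewise $U'$ does not contain $\tau_p$ and does not begin with $\tau_q$. So a braid move takes place within $U$, within $U'$, or on the four middle letters. This proves the claim.

None of these words has two equal consecutive letters. By Fact~\ref{fact:cox}(3), they are exactly the reduced words for $\sigma_1\sigma_2\sigma_3\sigma_4$. The same argument applied to $\sigma_8^{-1}\sigma_7^{-1}\sigma_6^{-1}\sigma_5^{-1}$ shows that this element has a reduced word beginning with a letter from $\supp(\sigma_8)$. That letter is not from $\supp(\sigma_1)$, so the word is of kind (b) with $U$ empty. Thus $p\in\supp(\sigma_1)$ and $q\in\supp(\sigma_8)$.
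\end{proof}

\begin{lemma}\label{lem:flats}
The image of a coarse embedding $h\colon\Z^3\to G_S$ is within Hausdorff distance $C$ of a flat, where $C$ depends only on $S$ and on a control for $h$.
\end{lemma}

\begin{proof}
Let $Y$ be the universal cover of $((S^1\times S^1)\vee S^1\vee S^1)\times S^1$, with its standard cell structure. It is contractible, and its $1$-skeleton is the Cayley graph of $A$. Its $3$-cells lie in the pairwise disjoint cubulated copies of $\R^3$ spanned by the flats.

For each edge of $\Gamma_S$ choose an edge path in $Y$ between its ends. This can be done $A$-equivariantly, since $A$ is torsion-free. Extend the Cayley graph of $G_S$ to a complex $X$ in two steps. First fill in each leaf to a copy of $Y$. Then, for each octagon $w\langle\tau_p,\tau_q\rangle$, attach a $2$-cell along the loop formed by its eight $\tau$-edges and the copies, in its eight leaves, of the path chosen for $\{p,q\}$.

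Collapsing each copy of $Y$ to a point gives the complex of Fact~\ref{fact:cox}(4), so $X$ is contractible. The group $G_S$ acts on $X$, transitively on the vertices, and each ball of $G_S$ spans a finite subcomplex. Hence for each $c$ there is $c'$ such that every reduced cellular cycle in a ball of radius $c$ bounds in the concentric ball of radius $c'$. The same is true in cubulated $\R^3$. All bounds below depend only on $S$ and the control.

By induction on dimension, extend $h$ to a chain map $h_\#\colon C_*(\R^3)\to C_*(X)$ such that, for some $c$, each cell with a vertex $v$ is sent into the subcomplex spanned by the $c$-ball about $h(v)$. Let $N$ be the union of these subcomplexes. It is locally finite, and its cells have bounded diameter.

For each vertex $g$ of $N$ choose $k(g)\in\Z^3$ with $d(h(k(g)),g)\le c$. Then $k$ is a coarse embedding for the metric induced from $G_S$, and $kh$ is at bounded distance from the identity. Induction on dimension now gives a chain map $k_\#\colon C_*(N)\to C_*(\R^3)$ staying at bounded distance from $k$. It also gives a chain homotopy $H$, of bounded displacement, between $k_\#h_\#$ and the identity. Since $h$ and $k$ are finite-to-one, all these maps extend to infinite chains.

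Let $z$ be the sum of all the positively oriented $3$-cubes of $\R^3$. We have $\partial z=0$, and there are no $4$-cells. So
\[
k_\#h_\#z-z=\partial Hz+H\partial z=0.
\]
Thus $h_\#z$ is a nonzero $3$-cycle in $N$. The coefficients of a $3$-cycle are constant on the coherently oriented cubes of each flat. Hence $N$ contains a whole flat $\Psi$, which therefore lies within $c$ of $h(\Z^3)$.

Finally, $k\res\Psi$ is a coarse embedding of $\Z^3$ into $\Z^3$. The same argument, with $\R^3$ in place of $X$, shows that its image is $c''$-dense for some $c''$. So $h(\Z^3)$ lies within bounded distance of $\Psi$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $F\colon G_S\to G_{S'}$ be a coarse embedding. There are a coarse embedding $f\colon A\to A$ and a constant $C$ such that:
\begin{enumerate}
\item the image of each flat is within Hausdorff distance $C$ of a flat, and distinct flats correspond to distinct flats;
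\item for every edge $\{p,q\}$ of $\Gamma_S$ with $d(p,q)>C$, there is an edge $\{P,Q\}$ of $\Gamma_{S'}$ with $d(P,f(p))\le C$ and $d(Q,f(q))\le C$.
\end{enumerate}
If $F$ is a quasi-isometric embedding, then so is $f$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:flats}, $F$ sends flats to within uniformly bounded Hausdorff distance of flats. Distinct flats are at infinite Hausdorff distance, so this defines an injection on flats.

Two flats lie in the same leaf if and only if some bounded neighbourhoods of them have unbounded intersection. Indeed, flats in one leaf contain parallel cosets of the direct factor $\Z$, and the converse follows from \eqref{eq:supp}. This condition is preserved and reflected by $F$. So there is an injection $\theta\colon W_S\to W_{S'}$ such that the leaf of $w$ is sent into a uniformly bounded neighbourhood of the leaf of $\theta(w)$.

Choose $f_w\colon A\to A$ so that $F(w,p)$ is at uniformly bounded distance from $(\theta(w),f_w(p))$. The $f_w$ are coarse embeddings with a common control, which is affine if that of $F$ is. Let $f=f_1$. Then (1) holds.

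Let $\{p,q\}$ be an edge of $\Gamma_S$. For $1\le l\le8$, put $p_l=p$ if $l$ is odd and $p_l=q$ if $l$ is even. Let $w_l=\tau_{p_1}\cdots\tau_{p_l}$, so that $w_0=w_8=1$. The elements $\sigma_l=\theta(w_{l-1})^{-1}\theta(w_l)$ are nontrivial and have product $1$.

The points $(w_{l-1},p_l)$ and $(w_l,p_l)$ are adjacent. By \eqref{eq:supp}, $\supp(\sigma_l)$ therefore lies at uniformly bounded distance from both $f_{w_{l-1}}(p_l)$ and $f_{w_l}(p_l)$. If $d(p,q)$ is large enough, the common control shows that cyclically consecutive supports are disjoint. Lemma~\ref{lem:octagon} now gives (2).
\end{proof}

\begin{corollary}\label{cor:rigid}
Suppose that $G_{\V\times\Z}$ coarsely embeds into $G_{\V'\times\Z}$. There are a coarse embedding $h\colon B\to B$, an injection $\Phi\mapsto\Phi'$ on planes, and $C\ge1$ such that:
\begin{enumerate}
\item $h(\Phi)$ is within Hausdorff distance $C$ of $\Phi'$;
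\item $C^{-1}d_\Phi(p,q)-C\le d_{\Phi'}(h(p),h(q))\le Cd_\Phi(p,q)+C$ for all $p,q,\Phi$;
\item for each $V\in\V$ with $|V|>C$ there are $P,Q$, within $C$ of $h(1),h(V)$ respectively, such that $P^{-1}Q$ or its inverse is in $\V'$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $f$ from Proposition~\ref{prop:rigid}, and let $h(p)$ be the $B$-coordinate of $f(p,0)$. The flats of $A$ are the sets $\Phi\times\Z$, so we obtain an injection $\Phi\mapsto\Phi'$ on planes.

The line $\{p\}\times\Z$ lies within distance $1$ of the two flats $pD\times\Z$ and $pbD\times\Z$. So the $B$-coordinates of its image stay uniformly close to two distinct planes. All paths between these planes pass through one vertex. Hence these coordinates stay uniformly close to $h(p)$.

The $\Z$-coordinate of $f(p,\cdot)$ is thus a coarse embedding $\Z\to\Z$, with control independent of $p$. Such a map sends the two ends to different ends, so its image is uniformly dense. Consequently some point $f(q,m)$ is within $d(h(p),h(q))+O(1)$ of $f(p,0)$. It follows that $h$ is a coarse embedding. Properties (1) and (3) follow by projecting to $B$.

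By (1), the restrictions of $h$ to planes are quasi-isometric embeddings with uniform constants. So for (2) it suffices to bound the distance between $\pi_{\Phi'}(h(p))$ and $h(\pi_\Phi(p))$.

Let $L$ be a Lipschitz constant for $h$. There is a $t_0$, independent of $\Phi$, such that points at distance at least $t_0$ from $\Phi$ are sent to distance more than $L$ from $\Phi'$. The $t$-th point of a geodesic from $\pi_\Phi(p)$ to $p$ is at distance $t$ from $\Phi$. So $\pi_{\Phi'}\circ h$ is constant on this geodesic from time $t_0$ on. The required distance is therefore at most $Lt_0$ plus the constant in (1).
\end{proof}

\section{Labels}\label{sec:labels}

We attach a coarse embedding $f_\alpha\colon B\to B$ to each $\alpha\in\omega^\omega$. We then define elements of $B$ on which these maps leave a recognizable trace.

\medskip
\textbf{Folds.} For $r,i\ge1$, let $\gamma_{r,i}\colon\Z\to D$ be the following unit speed lattice path. For positive times it goes from $(0,0)$ up to $(0,i)$, then right to $(r,i)$, and then down forever. For negative times put $\gamma_{r,i}(-m)=-\gamma_{r,i}(m)$. Then
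\begin{equation}\label{eq:fold}
\gamma_{r,i}(2i+r)=(r,0),
\end{equation}
and
\begin{equation}\label{eq:proper}
|\gamma_{r,i}(m)-\gamma_{r,i}(m')|\ge\max\big\{\min\{|m-m'|,r\},\ |m-m'|-4i\big\}.
\end{equation}
To see \eqref{eq:proper}, note that the path never moves left and moves up only $2i$ times. Moreover, an arc with both upward and downward steps contains $r$ horizontal steps.

Fix an injection $\nu$ from pairs of positive integers to positive integers. Say that $c\in D$ has \emph{type} $(r,i)$ if it is a nonzero multiple of $(1,\nu(r,i))$. Inverses and cubes of $c$ then have the same type.

Define $f_\alpha$ by recursion on normal forms. Let $f_\alpha(1)=1$. If $oc$ is in normal form with last syllable $c$, let $f_\alpha(oc)=f_\alpha(o)c'$, where:
\begin{itemize}
\item $c'=c^3$ if $c\in D$ or $c\in\langle b\rangle$;
\item $c'=b\,\gamma_{r,i}(m)\,b^{-1}$ if $c=a^m$ and $o$ ends in a $D$-syllable of type $(r,i)$ with $i\le\alpha(r)$;
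\item $c'=c$ in all other cases.
\end{itemize}
In the second case we say that the coset $o\langle a\rangle$ is \emph{folded}. For the zero sequence nothing is folded, and $f_0$ is an endomorphism.

\begin{lemma}\label{lem:falpha}
Each $f_\alpha$ is an injective $3$-Lipschitz coarse embedding, and $f_0$ is a bi-Lipschitz embedding.
\end{lemma}

\begin{proof}
Let $p\in B$ and let $c$ be a syllable. If $c\in D\cup\langle b\rangle$, then $f_\alpha(p)^{-1}f_\alpha(pc)=c^3$. If $c=a^m$, this element is $c$ unless $p\langle a\rangle$ is folded. In that case it has the form
\[
b\,\big(\gamma_{r,i}(s+m)-\gamma_{r,i}(s)\big)\,b^{-1},\qquad i\le\alpha(r),
\]
with nontrivial middle term. So $f_\alpha$ is $3$-Lipschitz.

The element $f_\alpha(p)^{-1}f_\alpha(q)$ arises from the normal form of $p^{-1}q$ by making one such replacement for each syllable. Only powers of $b$ can merge, and a syllable $b^m$ ends up with exponent $3m-1$, $3m$ or $3m+1$. Thus each old syllable gives its own syllable in the new normal form. This syllable is at least as long as the old one, except possibly for the middle terms of folds. This proves injectivity and the claim about $f_0$.

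Suppose that $d(f_\alpha(p),f_\alpha(q))\le C$, where $C\ge 1$. Then $p^{-1}q$ has at most $C$ syllables, and those not folded have length at most $C$. By \eqref{eq:proper}, a syllable folded by $\gamma_{r,i}$ has length at most $C$ if $r>C$, and at most $C+4\alpha(r)$ otherwise. So $d(p,q)\le C(C+4\max_{r\le C}\alpha(r))$.
\end{proof}

\textbf{The labels.} For $e\ge1$, the $e$-th \emph{label} is
\[
V_e=\prod_{1\le r,i\le2^e}\big(c_{e,r,i}\ a^{2i+r}\ c'_{e,r,i}\ b\big),
\]
with the factors in lexicographic order. Here $c_{e,r,i},c'_{e,r,i}\in D$ have type $(r,i)$, and are called the \emph{markers} of $V_e$. We choose them from left to right in the infinite word $V_1V_2\cdots$. Each marker of $V_e$ is given length at least $100^e(1+\ell)$, where $\ell$ is the total length of what precedes it.

Let $\lambda_e$ be the total length of the $2\cdot4^e$ markers of $V_e$. Then
\begin{equation}\label{eq:growth}
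|V_e|\le2\lambda_e,\qquad\lambda_{e'}\ge100^e\lambda_e\quad\text{for }e'>e.
\end{equation}

\begin{definition}
An \emph{$(\alpha_1,\dots,\alpha_k)$-descendant} of $V\in B$ is the last term of a sequence $V=V^0,V^1,\dots,V^k$ in which $V^l=f_{\alpha_l}(p_l)^{-1}f_{\alpha_l}(p_lV^{l-1})$ for some $p_l\in B$. We allow $k=0$.
\end{definition}

\begin{lemma}\label{lem:shape}
Every $(\alpha_1,\dots,\alpha_k)$-descendant of $V_e$ has normal form
\[
\prod_{1\le r,i\le2^e}\Big((c_{e,r,i})^{3^k}\ U_{r,i}\ (c'_{e,r,i})^{3^k}\ b^{3^k}\Big),
\]
where:
\begin{enumerate}
\item $U_{r,i}$ is either $a^{2i+r}$ or of the form $b^mcb^{-m}$ with $m\ge1$ and $c\in D$ nontrivial, and $|U_{r,i}|\le3^k(2i+r)$;
\item for all but at most $k$ pairs $(r,i)$, if $i\le\alpha_l(r)$ for some $l$, then $|U_{r,i}|\le3^kr$.
\end{enumerate}
\end{lemma}

\begin{proof}
The normal form and (1) follow by induction from the proof of Lemma~\ref{lem:falpha}. Call $U_{r,i}$ together with the two neighbouring syllables the $(r,i)$-\emph{block}.

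At step $l$, multiply $p_l$ by the syllables of $V^{l-1}$ one at a time. Call \emph{exceptional} the first syllable, if there is one, which does not exactly cancel the last syllable of the current product. All later syllables are appended without merging. Over the $k$ steps, at most $k$ blocks contain an exceptional syllable.

Consider any other block, and suppose that before step $l$ it is still of the form $c\,a^{2i+r}c'$. If its three syllables are appended, the middle one runs from $o$ to $oa^{2i+r}$, where $o$ ends in $c$. If all three cancel, it runs from $oa^{-(2i+r)}$ to $o$, where $o$ ends in $(c')^{-1}$. In both cases $o$ ends in a syllable of type $(r,i)$.

So the middle syllable is unchanged if $i>\alpha_l(r)$. Otherwise, by \eqref{eq:fold}, it becomes $b\,(r,0)\,b^{-1}$, which has length $r+2\le3r$. Each later step triples this length.
\end{proof}

The next lemma says that a coarse embedding cannot confuse two labels, and that it bounds the folds which occur.

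\begin{lemma}\label{lem:recog}
Let $h$ and $C$ be as in Corollary~\ref{cor:rigid}. There are $e_0,k_0\in\omega$ and $\beta\in\omega^\omega$ with the following property. Let $e\ge e_0$, $0\le j\le e$ and $V=f_0^j(V_e)$. Suppose that $P,Q$ are within $C$ of $h(1),h(V)$ respectively, and that $P^{-1}Q$ or its inverse is an $(\alpha_1,\dots,\alpha_k)$-descendant of $V_{e'}$. Then:
\begin{enumerate}
\item $e'=e$ and $k\le j+k_0$;
\item if $j=0$, then $\alpha_l(r)\le\beta(r)$ whenever $1\le l\le k$ and $\max\{r,\beta(r)\}<2^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $V$ has $2\cdot4^e$ syllables in $D$, each of length at least $100^e$. Let $\Phi$ be the plane of one of them. For large $e$, Corollary~\ref{cor:rigid}(2) gives
\begin{equation}\label{eq:compare}
(2C)^{-1}d_\Phi(1,V)\le d_{\Phi'}(P,Q)\le2C\,d_\Phi(1,V).
\end{equation}
Since $\Phi\mapsto\Phi'$ is injective, $P^{-1}Q$ has at least $2\cdot4^e$ syllables in $D$. By Lemma~\ref{lem:shape} it has at most $3\cdot4^{e'}$ of them. Hence $e'\ge e$.

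As $h$ is Lipschitz, there is a constant $C'$ such that
\[
3^k\lambda_{e'}\le|P^{-1}Q|\le C'3^j\lambda_e .
\]
For large $e$, \eqref{eq:growth} and $j\le e$ now force $e'=e$. Then $3^{k-j}\le C'$, which proves (1).

Let $j=0$, so that $k\le k_0$. The lengths of distinct markers of $V_e$ differ by a factor of at least $100^e$. The other $D$-syllables of the descendant have length at most $3^{k_0+1}2^e$. So for large $e$, \eqref{eq:compare} identifies the planes: if $\Phi$ is the plane of the marker $c$, then $\Phi'$ is the plane of the syllable $c^{\pm3^k}$ of $P^{-1}Q$.

The planes of $c_{e,r,i}$ and $c'_{e,r,i}$ are at distance $2i+r$. The two planes corresponding to them are at distance $|U_{r,i}|$. By Corollary~\ref{cor:rigid}(1) and the control of $h$, there is $\beta_0\in\omega^\omega$, independent of $e$, such that
\[
|U_{r,i}|\le3^{k_0}r\ \Longrightarrow\ i\le\beta_0(r).
\]

Put $\beta(r)=\beta_0(r)+k_0$. Suppose that $\alpha_l(r)>\beta(r)$ and $\max\{r,\beta(r)\}<2^e$. There are then at least $k_0+1$ integers $i$ with $\beta_0(r)<i\le\min\{\alpha_l(r),2^e\}$. By Lemma~\ref{lem:shape}(2), one of them satisfies $|U_{r,i}|\le3^{k_0}r$. This is a contradiction.
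\end{proof}

\section{Completeness}\label{sec:complete}

We begin with an observation which applies to all our reductions. A word is trivial in $G_S$ exactly when it is a consequence of finitely many relators in \eqref{eq:pres}. So $S\mapsto G_S\in\G_6$ is Borel. By Fact~\ref{fact:cox}(1), the marked group $G_S$ determines $S\cup S^{-1}$.

\begin{theorem}\label{thm:coarse}
For every analytic quasi-order $R$ on a standard Borel space there is an injective Borel map $x\mapsto G_x\in\G_6$ such that $x\mathrel Ry$ if and only if $G_x$ coarsely embeds into $G_y$.
\end{theorem}

\begin{proof}
Identify the space with a Borel subset of $2^\omega$, and extend $R$ by equality. Thus we may assume that $R$ is defined on $2^\omega$. Let $(u_e)_{e\ge1}$ enumerate $2^{<\omega}$ without repetitions.

For $y\in2^\omega$, let $\V_y$ consist of all $(\alpha_1,\dots,\alpha_k)$-descendants of $V_e$, where $e\ge1$ and $(x_l,y_l,\alpha_l)_{l\le k}$ is a chain from $u_e$ to $y\res|u_e|$. Put $G_y=G_{\V_y\times\Z}$.

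For each $V\in B$ the set $\{y:V\in\V_y\}$ is open, so $y\mapsto G_y$ is Borel. By Lemma~\ref{lem:shape}, $V_e\in\V_y\cup\V_y^{-1}$ exactly when $u_e$ is an initial segment of $y$. So the map is injective.

Suppose that $x\mathrel Ry$, and take a witness $(x,y,\alpha)$. Appending it to chains shows that $f_\alpha(p)^{-1}f_\alpha(pV)\in\V_y$ for all $p\in B$ and $V\in\V_x$. By Lemma~\ref{lem:falpha} and Proposition~\ref{prop:flex}(2), $G_x$ coarsely embeds into $G_y$.

Conversely, suppose that $G_x$ coarsely embeds into $G_y$. Take $h,C$ from Corollary~\ref{cor:rigid}, and $k_0,\beta$ from Lemma~\ref{lem:recog}. For each $n$, let $e(n)$ satisfy $u_{e(n)}=x\res n$. Then $e(n)\to\infty$ and $V_{e(n)}\in\V_x$.

For large $n$, Corollary~\ref{cor:rigid}(3) and Lemma~\ref{lem:recog}(1) give a chain of length at most $k_0$ from $x\res n$ to $y\res n$. By Lemma~\ref{lem:recog}(2), these chains satisfy the hypothesis of Lemma~\ref{lem:chains}. Hence $x\mathrel Ry$.
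\end{proof}

\begin{theorem}\label{thm:qie}
There is an injective Borel reduction of $\trianglelefteq$ to quasi-isometric embeddability on $\G_6$.
\end{theorem}

\begin{proof}
For $x\in\Omega$ put $\V_x=\{f_0^j(V_e):e\ge1,\ j\ge x_e\}$, and send $x$ to $G_{\V_x\times\Z}$. This map is Borel. It is injective because the elements $f_0^j(V_e)^{\pm1}$ are pairwise distinct.

If $y_e\le x_e+k$ for all $e$, where $k\in\omega$, then the endomorphism $f_0^k$ maps $\V_x$ into $\V_y$. Proposition~\ref{prop:flex}(2) gives a quasi-isometric embedding.

Conversely, suppose that there is an embedding, even just a coarse one. Apply Corollary~\ref{cor:rigid}(3) and Lemma~\ref{lem:recog}(1) with $j=x_e$. For all large $e$ we obtain $k$ with $y_e\le k\le x_e+k_0$. So $x\trianglelefteq y$.
\end{proof}

\section{Quasi-isometry}\label{sec:qi}

To obtain maps which are onto, we use shears of $A=B\times\Z$ in place of folds. For $n\ge1$ let $K_n=100\cdot n!$ and
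\[
v_n=a^{K_n+1}b\,a^{K_n+2}b\cdots a^{K_n+20}b,\qquad\ell_n=|v_n|=20K_n+230 .
\]

\begin{lemma}\label{lem:shear}
For every bounded sequence of integers $(t_n)$ there is a Lipschitz function $\psi\colon B\to\Z$ such that $\psi(pv_n)=\psi(p)+t_n\ell_n$ for all $p$ and $n$.
\end{lemma}

\begin{proof}
It suffices to define $\psi$ on the free group $\langle a,b\rangle$ and compose with the retraction which kills $D$. In the Cayley tree of $\langle a,b\rangle$, an \emph{$n$-track} is a path spelling $v_n$. Tracks traverse all their edges in the positive direction.

Two distinct tracks share at most one $b$-edge. Otherwise they share a subpath $ba^kb$, and $k$ determines both $n$ and the position in $v_n$. So an $n$-track meets any other track in a segment with at most $2(K_n+20)+1\le\ell_n/8$ edges.

The \emph{top} of a track is its vertex nearest to $1$. Well-order all the tracks so that the distance from the top to $1$ is nondecreasing. Suppose that an $n$-track $\eta$ shares an edge with an earlier track $\eta'$. Both tops lie on the geodesic from that edge to $1$, so $\eta'$ contains the top of $\eta$. Hence the shared edge lies within $\ell_n/8$ of the top of $\eta$. In total, at most $\ell_n/4$ edges of $\eta$ belong to earlier tracks.

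Let $t=\max_n|t_n|$. By recursion on the well-order, we give the edges integer weights in $[-2t,2t]$ so that each $n$-track has total weight $t_n\ell_n$. When we reach an $n$-track, the weight still to be supplied has absolute value at most
\[
t\ell_n+2t\cdot\ell_n/4=2t\cdot3\ell_n/4.
\]
At least $3\ell_n/4$ of its edges have no weight yet, so the recursion can continue. Every edge lies on some track. Let $\psi(p)$ be the signed sum of the weights along the geodesic from $1$ to $p$.
\end{proof}

For $x\in\Omega$ put
\[
M_n(x)=\ell_n(\ell_n+x_n),\qquad S_x=\{(v_n,M_n(x)):n\ge1\}\subseteq A .
\]
The map $x\mapsto G_{S_x}$ is Borel and injective.

\begin{theorem}\label{thm:qi}
For $x,y\in\Omega$ the following are equivalent:
\begin{enumerate}
\item $\sup_n|x_n-y_n|<\infty$;
\item $G_{S_x}$ and $G_{S_y}$ are bi-Lipschitz equivalent;
\item $G_{S_x}$ and $G_{S_y}$ are quasi-isometric;
\item $G_{S_x}$ embeds quasi-isometrically into $G_{S_y}$.
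\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), and apply Lemma~\ref{lem:shear} with $t_n=y_n-x_n$. The map $f(p,m)=(p,m+\psi(p))$ is a bi-Lipschitz bijection of $A$. It satisfies
\[
f\big(q\cdot(v_n,M_n(x))\big)=f(q)\cdot(v_n,M_n(y))\qquad(q\in A,\ n\ge1).
\]
So it is an isomorphism from $\Gamma_{S_x}$ to $\Gamma_{S_y}$, and Proposition~\ref{prop:flex}(1) gives (2). Clearly (2) implies (3), and (3) implies (4).

Assume (4), and let $f\colon A\to A$ be the quasi-isometric embedding given by Proposition~\ref{prop:rigid}. For large $n$ and every $m$, the points $f(1,m)$ and $f(v_n,m+M_n(x))$ are uniformly close to the ends of an edge of $\Gamma_{S_y}$, given by some $(v_{n'},M_{n'}(y))$. The lengths of the two edges agree up to a bounded factor. They lie in $[\ell_n^2,2\ell_n^2]$ and $[\ell_{n'}^2,2\ell_{n'}^2]$ respectively. Since $\ell_{n+1}/\ell_n\to\infty$, we get $n'=n$ for all large $n$, independently of $m$.

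Let $\varphi(m)$ be the $\Z$-coordinate of $f(1,m)$, so that $\varphi$ is Lipschitz. Put
\[
\Delta_n(m)=\varphi(m+M_n(x))-\varphi(m).
\]
The points $(v_n,m+M_n(x))$ and $(1,m+M_n(x))$ are at distance $\ell_n$. So there is $C'$ such that, for all large $n$ and all $m$,
\[
\big|\,|\Delta_n(m)|-M_n(y)\,\big|\le C'\ell_n .
\]
The functions $\Delta_n$ have a common Lipschitz constant, while $M_n(y)-C'\ell_n\to\infty$. Hence $\Delta_n$ has constant sign when $n$ is large.

Let $c=\limsup_{m\to+\infty}|\varphi(m)|/m$. Since $\varphi$ is Lipschitz, $c$ can be computed along the multiples of $M_n(x)$. Summing $\Delta_n$ along these multiples gives
\[
|cM_n(x)-M_n(y)|\le C'\ell_n\qquad\text{for all large }n .
\]
Dividing by $\ell_n^2$ and letting $n\to\infty$ shows that $c=1$. The same inequality now reads $|x_n-y_n|\le C'$, which proves (1).
\end{proof}

\section{Strongly invariant universality}\label{sec:univ}

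\begin{proof}[Proof of the Main Theorem]
Let $\preceq$ be one of the three relations, and let $R$ be a relation of the corresponding class on a space $X$. We have seen that $\preceq$ belongs to that class. By Lemma~\ref{lem:ksigma} and Theorems~\ref{thm:coarse}, \ref{thm:qie} and~\ref{thm:qi}, there is an injective Borel reduction $x\mapsto H_x$ of $R$ to $\preceq$. This proves completeness.

The set $\{(H,x)\in\G\times X:H\cong H_x\}$ is Borel. Its sections over $\G$ are countable, because the reduction is injective and isomorphism classes in $\G$ are countable. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kec}, its projection $\mathcal B\subseteq\G$ is Borel, and there is a Borel map $\zeta\colon\mathcal B\to X$ with $H_{\zeta(H)}\cong H$.

The set $\mathcal B$ is closed under isomorphism, and isomorphic groups are quasi-isometric. So $x\mapsto H_x$ and $\zeta$ induce mutually inverse isomorphisms between the quotient orders of $R$ and of ${\preceq}\res\mathcal B$.
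\end{proof}

\section{Further results and open problems}\label{sec:further}

Eventual equality of sequences in $2^\omega$ is a $K_\sigma$ equivalence relation. Kechris and Louveau \cite{KL} proved that it is not Borel reducible to the orbit relation of any Borel action of a Polish group. Part (1) of the Main Theorem therefore has the following consequence.

\begin{corollary}
Quasi-isometry of finitely generated groups is not Borel reducible to the orbit relation of any Borel action of a Polish group. In particular, it is strictly more complex than isomorphism of finitely generated groups.
\end{corollary}

Theorem~\ref{thm:qi} also shows that bi-Lipschitz equivalence and quasi-isometric bi-embeddability are complete $K_\sigma$ equivalence relations on $\G$. Next, apply Theorem~\ref{thm:coarse} to equivalence relations, and in particular to one with a non-Borel class.

\begin{corollary}
Coarse bi-embeddability is a complete analytic equivalence relation on $\G$. There is a finitely generated group whose coarse bi-embeddability class is not Borel.
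\end{corollary}

All our groups contain nonabelian free subgroups, and the proof of Lemma~\ref{lem:shear} depends on this.

\begin{question}
Is quasi-isometry still complete $K_\sigma$ on finitely generated amenable groups, or on solvable ones? Is coarse embeddability still complete analytic on these classes?
\end{question}

Our groups also map onto $\Z$, so they are neither simple nor Kazhdan.

\begin{question}
Does the Main Theorem hold for finitely generated simple groups, or for groups with property (T)?
\end{question}

\end{document}
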